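\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}

\title{Universality in random graphs for spanning trees of arbitrary degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to an absolute constant factor, the threshold for $G(n,p)$ to contain all members of an arbitrary family of spanning trees simultaneously. It has the same order as the largest threshold of a single member, and it can be read off from the degree sequences. For the family of all trees with maximum degree at most $\Delta$, the threshold has order $\min\{1,(\ln n+\Delta\ln\Delta)/n\}$ for every $\Delta=\Delta(n)$. This extends a theorem of Cohen Antonir, Lichev and Zhukovskii from constant $\Delta$ to the whole range. For trees in which every vertex has $o(np)$ non-leaf neighbours, we also find the leading constant whenever $\ln n\ll np\ll n$.
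\end{abstract}

\maketitle

\section{Introduction}

Given a family $\cF$ of $n$-vertex graphs, call a graph \emph{$\cF$-universal} if all members of $\cF$ embed into it. Let $p_c(\cF)$ be the value of $p$ at which $G(n,p)$ is $\cF$-universal with probability $1/2$. Clearly $p_c(\cF)\ge\max_{F\in\cF}p_c(\{F\})$. A union bound does not reverse this inequality for spanning trees: there are exponentially many of them, and when $p=O(\ln n/n)$ each is missing with probability at least $n^{-O(1)}$. We show that the two sides nevertheless have the same order for every family of spanning trees, with no restriction on the degrees, and we compute this order.

\subsection{Tree universality}

Let $\cT_{n,\Delta}$ be the family of $n$-vertex trees with maximum degree at most $\Delta$. After work of Alon, Krivelevich and Sudakov~\cite{AKS} on almost spanning trees, Montgomery~\cite{Mon19} confirmed a conjecture of Kahn by showing that, for fixed $\Delta$, whp\footnote{With probability tending to $1$ as $n\to\infty$.} $G(n,C_\Delta\ln n/n)$ is $\cT_{n,\Delta}$-universal. The result closest to ours is due to Cohen Antonir, Lichev and Zhukovskii~\cite[Theorem~1]{CLZ}, who replaced $C_\Delta$ by an absolute constant. Their theorem is also for fixed $\Delta$, and they suggest that their method may reach $\Delta=(\ln\ln n)^{1-o(1)}$. Very recently, Chen and Zhang~\cite{CZ} proved that $(n,d,\lambda)$-graphs with $d/\lambda\ge C\Delta^4$ are $\cT_{n,\Delta}$-universal.

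\subsection{Trees with large degrees}

For growing $\Delta$, universality of $G(n,p)$ was proved by Johannsen, Krivelevich and Samotij~\cite{JKS} when $\Delta\ge\ln n$ and $p\ge C\Delta n^{-1/3}\ln n$, and by Ferber, Nenadov and Peter~\cite{FNP} when $p\gg\Delta^{12}n^{-1/2}(\ln n)^3$. Yan~\cite{Yan} studied the dense range $\Delta\ge n/\ln n$.

More is known about one prescribed tree. Krivelevich~\cite{Kri} showed that $np\ge C_\eps\Delta\ln n+n^\eps$ suffices, and Montgomery~\cite{Mon14} that $np\ge\Delta(\ln n)^5$ does. Building on~\cite{FKNP}, Tran~\cite{Tran} located the threshold of any single tree up to a logarithmic factor. Krivelevich's bound is tight for $\Delta=n^{\Omega(1)}$, because a tree may have a smaller dominating set than $G(n,p)$. This obstruction goes back to Koml\'os, S\'ark\"ozy and Szemer\'edi~\cite{KSS}, and our parameter is a quantitative form of it.

\subsection{Main results}

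For a tree $T$ with degrees $d_1\ge\dots\ge d_n$, set
\[
f_T(k)=n-\sum_{i=1}^k(d_i-2)\qquad\text{and}\qquad
\rho(T)=\max_{1\le k\le n}\ \frac nk\ln\frac n{f_T(k)}.
\]
Roughly $f_T(k)$ vertices of $T$ have no neighbour among its $k$ vertices of largest degree. In $G(n,p)$, a set of size $k$ misses about $n\e^{-pk}$ vertices. Thus $\rho(T)$ is the least value of $np$ at which these two counts are compatible for all $k$.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, for every $p\ge C\ln n/n$, whp $G(n,p)$ simultaneously contains all $n$-vertex trees $T$ with $\rho(T)\le np/C$. Moreover, for every non-empty family $\cF$ of $n$-vertex trees,
\[
p_c(\cF)=\Theta\Big(\min\Big\{1,\ \frac{\ln n+\max_{T\in\cF}\rho(T)}n\Big\}\Big)
=\Theta\Big(\max_{T\in\cF}p_c(\{T\})\Big),
\]
where the implied constants are absolute.
\end{thm}

We deduce this from a sharp result. The \emph{inner tree} $T^\circ$ is obtained from $T$ by deleting all leaves.

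\begin{thm}\label{thm:sharp}
For every $\eps\in(0,1)$ there is $C$ such that, if $C\ln n/n\le p\le1/C$, then whp $G(n,p)$
\begin{enumerate}[\normalfont(a)]
\item contains all $n$-vertex trees $T$ with $\rho(T)\le(1-\eps)np$ and $\Delta(T^\circ)\le np/C$, and
\item contains no $n$-vertex tree $T$ with $\rho(T)\ge(1+\eps)np$.
\end{enumerate}
\end{thm}

The condition on $T^\circ$ holds for all caterpillars, for instance. It cannot be omitted from (a); see Proposition~\ref{prop:example}.

\begin{cor}\label{cor:Delta}
For every $\Delta=\Delta(n)\ge2$, we have $p_c(\cT_{n,\Delta})=\Theta(\min\{1,(\ln n+\Delta\ln\Delta)/n\})$. If $\ln n/\ln\ln n\ll\Delta\ll n/\ln n$, then $\Delta\ln\Delta/n$ is a sharp threshold for $\cT_{n,\Delta}$-universality.
\end{cor}

In particular, the conclusion of \cite[Theorem~1]{CLZ} holds for all $\Delta\le\ln n/\ln\ln n$, and the order of this bound is best possible.

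\subsection{Proof strategy}

If $T$ has many leaves, we embed them last by Hall's theorem. For this, the vertices carrying the leaves must dominate everything left over. The covering lemma used for this purpose in~\cite{CLZ,Mon19} needs many vertices that are far apart in $T$, and a tree with large degrees need not have them.

Our main tool, Proposition~\ref{prop:serve}, dominates a prescribed set even when the degrees are linear in $np$. A typical target is reached by a short path from low in the tree, and rare targets by longer paths from higher up. The tree may be barely deeper than the radius of $G(n,p)$, so these paths must have nearly optimal length. We choose paths of all lengths together, using Haxell's alternating argument~\cite{Hax95}, so that the many short paths cannot block the few long ones. (A related hypergraph matching criterion was applied to universality in~\cite{CFNS}.)

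If $T^\circ$ has linear size, we embed the vertices of largest degree and their neighbours first. We then fill the long paths between them using the linking systems of~\cite{CLZ}, the only deep result that we quote. If $T^\circ$ is small, we embed most of it and isolate the set responsible for all failures of Hall's condition. The rest of $T^\circ$ then dominates or covers this set.

\subsection{Further challenges}

We do not determine the constant in front of $\ln n$; for bounded $\Delta$, it is conjectured in~\cite{CLZ,Mon19} to be $1+o(1)$. Corollary~\ref{cor:Delta} suggests that the sharp threshold is $\max\{\ln n,\Delta\ln\Delta\}/n$ for all $\Delta\ll n/\ln n$. For families with $\Delta(T^\circ)=\Theta(np)$, we obtain the order of the threshold but not its leading constant.

\subsection{Organisation}

Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:roadmap} proves the lower bounds and reduces the upper bounds to Theorem~\ref{thm:admissible}. Section~\ref{sec:dom} proves the domination result. Sections~\ref{sec:large} and~\ref{sec:small} prove Theorem~\ref{thm:admissible} for large and small inner trees, respectively.

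\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $|F|$ for the number of vertices of $F$, and $N_T(S)$ for the set of vertices outside $S$ with a $T$-neighbour in $S$. In the host graph $G$, the set of all vertices with a neighbour in $X$ is $\Gamma(X)$; it may meet $X$. A host vertex is \emph{unused} if it is outside the image of the current partial embedding. In a rooted tree, every vertex is its own descendant, and a \emph{branch} at $v$ consists of the descendants of a child of $v$. A \emph{downward path} runs away from the root, from its \emph{first} vertex to its \emph{last}.

Given a small $\eps>0$, choose constants from right to left, each sufficiently small, so that
\[
1/C\ll\delta\ll\beta_2\ll\gamma\ll\beta_1\ll1/K\ll\eps.
\]
Let $n$ be large, $C\ln n/n\le p\le1/C$ and $G\sim G(n,p)$. Sections~\ref{sec:prelim} and~\ref{sec:dom} apply to both values $\beta\in\{\beta_1,\beta_2\}$. Put
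\[
d=np,\quad m=\frac{n\ln d}d,\quad t=\lceil Km\rceil,\quad R=\Big\lceil\frac{2\ln n}{\ln d}\Big\rceil,\quad
\Lambda=\delta d,\quad D=\lfloor\beta d\rfloor,\quad\sigma=\lfloor\beta/p\rfloor.
\]
Note that $\ln n\le m\le t=o(n)$, $\sigma\le t$, $R\ln d\le3\ln n$, $D^R>\Lambda^R>n$ and $\beta^2n/4\le D\sigma\le\beta^2n$. A forest is \emph{small} if it has at most $\beta^3n$ vertices and maximum degree at most $\Lambda$.

Before sampling $G$, fix $50$ disjoint sets of $\lceil200\beta n\rceil$ vertices, called \emph{classes}, and let $V_0$ be the set of remaining vertices. Each stage of an embedding takes place in classes that no earlier stage has worked in. We never need more than $50$.

\subsection{Probabilistic lemmas}

We use Chernoff's bounds~\cite[Theorem~2.1]{JLR} and the estimate $\mathbb P(X\ge a)\le(\e\,\mathbb EX/a)^a$ for binomial $X$.

\begin{lemma}\label{lem:random}
Whp $G$ has the following properties.
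\begin{enumerate}[\normalfont(G1)]
\item Every vertex has degree at most $(1+\beta)d$, at least $100\beta d$ neighbours in each class, and at least $(1-\eps/4)d$ neighbours in $V_0$.
\item For every set $X$ and all sets $Y_x\subseteq\Gamma(x)$, $\big|\bigcup_{x\in X}Y_x\big|\ge\sum_{x\in X}|Y_x|-(p|X|+2\beta)d|X|$.
\item If $S,X$ are disjoint sets with no edge between them and $|X|\ge t$, then $|X|\le n\e^{-(1-\eps/10)p|S|}$. In particular, $G$ is \emph{$t$-joined}: any two disjoint $t$-sets are joined by an edge.
\item Every set of $y\le2t$ vertices spans at most $30pty$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Chernoff's bounds give (G1). The difference $\sum|Y_x|-|\bigcup Y_x|$ cannot decrease when the $Y_x$ are enlarged. So for (G2) it suffices to show that $|\Gamma(X)\setminus X|\ge(1-pk-\beta)dk$ when $|X|=k\le1/p$. The left side is binomial with mean between $(1-pk-\beta/2)dk$ and $dk$, so this fails with probability at most $\e^{-\beta^2dk/8}\le n^{-2k}$.

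For (G3), we may assume that $1\le k=|S|\le\lceil2m\rceil$, since for $k=\lceil2m\rceil$ the claimed bound is below $t$. The number of vertices outside $S\cup\Gamma(S)$ is stochastically dominated by $\mathrm{Bin}(n,\e^{-pk})$. Let $u=\max\{t,n\e^{-(1-\eps/10)pk}\}$. If $pk\le20/\eps$, then $u$ exceeds the mean by $\Omega_\eps(dk)$. The complementary binomial has mean at most $dk$, so $u$ is reached with probability at most $n^{-2k}$. Otherwise this probability is at most $\e^{-\eps pku/20}\le d^{-2k}$, while $\binom nk\le d^k$.

Finally, (G4) fails with probability at most $\sum_{y=1}^{2t}(\e n/y)^y(y/(20t))^{30pty}\le\sum_{y\ge1}d^{-y}$.
\end{proof}

We assume these properties from now on. By (G2), for sets $Y_x\subseteq\Gamma(x)$, $x\in X$,
\begin{align}
\textstyle|\bigcup Y_x|&\ge40D\min\{|X|,\sigma\}&&\text{if all }|Y_x|\ge50\beta d,\label{eq:E1}\\
\textstyle|\bigcup Y_x|&\ge(1-\eps)d|X|&&\text{if all }|Y_x|\ge(1-\eps/3)d\text{ and }p|X|\le\eps/2.\label{eq:E2}
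\end{align}
An \emph{anchor} of a set $W$ is a vertex with at least $50\beta d$ neighbours in $W$. A non-empty set is a \emph{pool} if all its vertices are anchors of it. Every class is a pool, and all vertices of $G$ are its anchors.

\begin{lemma}\label{lem:growth}
Let $A\subseteq Z$, where $A$ is a non-empty set of anchors of a pool $W$. Suppose that $0\le r\le D$, $|Z|\le D|A|$ and $|Z|+2r|A|\le\beta^2n$. Then at least $\min\{|A|D^r,\beta^2n\}$ vertices are ends of paths of length $r$ that start in $A$ and continue in $W\setminus Z$.
\end{lemma}

\begin{proof}
Put $u=\min\{|A|D^r,\lceil\beta^2n\rceil\}$ and $u_i=\max\{|A|,\lceil u/D^{r-i}\rceil\}$. Starting from $U_0=A$, choose disjoint sets $U_{i+1}\subseteq\Gamma(U_i)\cap W\setminus Z$ of size $u_{i+1}$. This is possible by \eqref{eq:E1}, since $|Z|+u_1+\dots+u_{i+1}\le\min\{3Du_i,4\beta^2n\}$.
\end{proof}

\subsection{Matchings}

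Besides Hall's theorem, we use the Mendelsohn--Dulmage theorem~\cite{MD}: if one matching of a bipartite graph covers a subset of the first part and another covers a subset of the second, then their union contains a matching covering both subsets.

The next lemma is Haxell's~\cite{Hax95}. We repeat the argument because we need the structure of the obstruction.

\begin{lemma}\label{lem:haxell}
Let $(\cR_b)_{b\in B}$ be finitely many finite families of non-empty sets, with no choice of pairwise disjoint representatives. Then there are a non-empty $X\subseteq B$ and families $\cM_1,\cM_2\subseteq\bigcup_{b\in X}\cR_b$, each consisting of fewer than $|X|$ pairwise disjoint sets, such that every member of $\bigcup_{b\in X}\cR_b$ meets a member of $\cM_1\cup\cM_2$.
\end{lemma}

\begin{proof}
Take a maximal $B'\subset B$ that has disjoint representatives $(M_b)_{b\in B'}$, and fix $b_0\in B\setminus B'$. Consider sequences $e_1,\dots,e_s$ of the following kind. Let $X_i$ consist of $b_0$ and all $b$ for which $M_b$ meets $e_1\cup\dots\cup e_i$. We require $e_{i+1}\in\bigcup_{b\in X_i}\cR_b$ to be disjoint from $e_1,\dots,e_i$ and from all $M_b$ with $b\in X_i\setminus\{b_0\}$. Let $a_i$ count the sets $M_b$ meeting $e_i$. Choose the representatives and the sequence so that $(a_1,\dots,a_s,\infty)$ is lexicographically least. Then the sequence cannot be extended.

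Suppose that $a_i=0$, where $e_i\in\cR_b$ and $b\in X_{i-1}$. By maximality of $B'$, $b\ne b_0$, so $M_b$ meets exactly one $e_j$, and $j<i$. Replacing $M_b$ by $e_i$ and stopping at $e_j$ lowers $a_j$ and preserves $a_1,\dots,a_{j-1}$, a contradiction. Hence all $a_i\ge1$, and $s<|X_s|$. Take $X=X_s$, $\cM_1=\{e_1,\dots,e_s\}$ and $\cM_2=\{M_b:b\in X\setminus\{b_0\}\}$.
\end{proof}

\subsection{Decomposing trees}

A \emph{split} of a rooted tree is given by a vertex $v$ and some branches at $v$. The \emph{lower part} consists of these branches and the root $v$. The \emph{upper part} is obtained by deleting these branches. If some vertices are \emph{marked}, a \emph{$j$-slot} is a downward path with $j$ vertices that avoids the root and whose last vertex is marked.

\begin{lemma}\label{lem:split}
Consider a rooted tree with marked vertices and maximum degree at most $\Lambda$.
\begin{enumerate}[\normalfont(a)]
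\item If it has at least $x\ge1$ marked non-root vertices, then the lower part of some split has between $x$ and $2x$ marked non-root vertices.
\item If it has $N\ge12$ disjoint $j$-slots, then both parts of some split have at least $N/4$.
\item If it has $N\ge2\Lambda$ disjoint $j$-slots, then it has at least $N/(4\Lambda)$ disjoint $(j+1)$-slots.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take a lowest vertex with at least $x$ marked proper descendants. Each of its branches has fewer than $x+1$ marks. Take one branch with at least $x$ marks if there is one, and otherwise add branches until $x$ is reached. For (b), apply (a) to the last vertices of the slots with $x=N/3$; at most one slot contains the splitting vertex.

For (c), select at least $N/\Lambda-1$ slots whose first vertices have distinct non-root parents. Join two of them if the parent of the first vertex of one lies on the other. This defines a forest, so at least half of the selected slots form an independent set. Extend these upwards by one vertex.
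\end{proof}

For downward paths $P,P'$, say that $P'$ is \emph{below} $P$ if its first vertex is a descendant of the first vertex of $P$.

\begin{lemma}\label{lem:dichotomy}
For any $N$ disjoint downward paths in a rooted tree and any $\lambda\in\mathbb N$, one of the following holds.
\begin{enumerate}[\normalfont(I)]
\item There is an antichain of these paths such that each member has at most $8\lambda$ paths below it, and at least $N/2$ paths are below some member.
\item There are at least $N/(4\lambda)$ disjoint chains $P_1,\dots,P_\lambda$ of these paths, each path below the preceding one, such that any path of another chain that is below $P_1$ is also below $P_\lambda$.
\end{enumerate}
In \textup{(II)}, the \emph{spines} of the chains, which run from the first vertex of $P_1$ to the last vertex of $P_\lambda$, are disjoint.
\end{lemma}

\begin{proof}
The relation ``below'' orders the paths as a rooted forest. Call a path heavy if more than $8\lambda$ paths are below it. If at most $N/2$ are heavy, the highest non-heavy paths give (I). Otherwise, the heavy paths form a forest with fewer than $N/(8\lambda)$ leaves. It decomposes into fewer than $N/(4\lambda)$ chains in which every member but the last has exactly one heavy child. Cutting these into chains of size $\lambda$ discards fewer than $N/4$ paths and gives (II).

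If two spines meet, then the first vertex of one lies on the other. By (II) it lies on the path $P_\lambda$ of that other chain, contradicting disjointness.
\end{proof}

\subsection{Rollback}

We use the embedding method of Friedman and Pippenger~\cite{FP} and Haxell~\cite{Hax01}, with the deletion step developed in~\cite{DKN,Gle,Mon19}. Fix vertex sets $W\subseteq A$ and integers $a,\tau\ge1$. A \emph{state} is a set $S\subseteq W$ with a map $\pi:S\to A$ such that $\pi(v)$ is adjacent to $v$, and every vertex has at most $a$ preimages, called its \emph{children}. It is \emph{good} if
\[
g(X):=|\Gamma(X)\cap W\setminus S|-a|X|+|\pi^{-1}(X)|\ge0\qquad\text{for all }X\subseteq A\text{ with }|X|\le2\tau.
\]

\begin{lemma}\label{lem:rollback}
Let $N\ge0$. Suppose that, for $X\subseteq A$, the set $\Gamma(X)\cap W$ has size at least $a|X|$ when $|X|\le\tau$, and at least $a|X|+N$ when $\tau<|X|\le2\tau$. Then the empty state is good, and deleting vertices from a good state keeps it good. In a good state with $|S|<N$, any $x\in A$ with fewer than $a$ children can be given a new child so that the state stays good.
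\end{lemma}

\begin{proof}
The first claim is immediate, and deletions do not decrease $g$. Call $X$ tight if $|X|\le2\tau$ and $g(X)=0$. If $|S|<N$, tight sets have size at most $\tau$. As $g$ is submodular, unions of tight sets are then tight. A vertex $v\in\Gamma(x)\cap W\setminus S$ is unsuitable only if $v\in\Gamma(X_v)$ for some tight $X_v\not\ni x$. If all such $v$ were unsuitable, the tight set $X=\bigcup X_v$ would satisfy $g(X\cup\{x\})=|\pi^{-1}(x)|-a<0$, a contradiction.
\end{proof}

By \eqref{eq:E1}, the lemma applies to any pool and its anchors with $a=5D$, $\tau=\sigma$ and $N=\beta^2n$. For $w\le D^h$, an \emph{$(h,w)$-fan} is a rooted tree of height $h$ with $\lceil w/D^{h-i}\rceil$ vertices at depth $i$ and at most $D$ children per vertex. It has at most $h+2w$ non-root vertices. Those at depth $h$ are its \emph{tips}.

\begin{lemma}\label{lem:extend}
Let $W$ be a pool.
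\begin{enumerate}[\normalfont(a)]
\item If the roots of a small forest are embedded on anchors outside $W$, then its other vertices can be embedded in $W$. If $W$ is a class, components without an embedded root are also allowed.
\item Let $(x_i,y_i)$ be pairs of distinct anchors outside $W$, with no vertex in more than two pairs. Let $L_i\ge2R$ be integers with sum at most $\beta^3n$. Then there are internally disjoint $x_iy_i$-paths with $L_i$ internal vertices, all in $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), add the vertices one at a time. Start each unrooted component as a child of a different unused vertex outside $W$. For (b), treat the pairs in turn. Grow an $(L_i-R,t)$-fan from $x_i$ and an $(R,t)$-fan from $y_i$, take an edge between their sets of tips, and delete all new vertices off the resulting path.
\end{proof}

The following is a variant of the covering argument in~\cite[Section~4]{Mon19}.

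\begin{lemma}\label{lem:cover}
Let $B$ be a set of anchors of a pool $W$, and let $h\in\mathbb N$. Let $F$ be a small rooted forest whose roots are embedded on anchors outside $W$, and suppose that $F$ has $2|B|$ disjoint downward paths avoiding the roots.
\begin{enumerate}[\normalfont(a)]
\item If the paths have $2h+1$ vertices, the embedding extends to $F$ within $W$ so that all but at most $n/D^h$ vertices of $B$ are adjacent to the images of the last vertices of distinct paths.
\item If they have $2h+2$ vertices and $B$ consists of unused vertices outside $W$, it extends within $W\cup B$ so that all but at most $n/D^h$ vertices of $B$ are used.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in rounds, and process the paths by increasing depth of their first vertices. Suppose that $x>n/D^h$ vertices of $B$ are untreated at the start of a round. Put $w=\lceil2t/x\rceil\le D^h$ and grow an $(h,w)$-fan from each of them. To process a path, embed its first vertex and all missing ancestors, and grow an $(h,w)$-fan from the image of the first vertex. Suppose that one of its tips is adjacent to a tip of the fan of an untreated $b$. Then embed the path along the two fans, ending next to $b$ in (a) and at $b$ in (b), and call $b$ treated. Otherwise the path \emph{fails}, and its other vertices are later embedded like ordinary vertices of $F$. Once $\lceil x/2\rceil$ vertices have been treated, end the round and delete all fan vertices outside the embedding.

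During a round, the fans of the untreated vertices have at least $t$ tips. As $G$ is $t$-joined, fewer than $\lceil x/2\rceil$ paths fail. So the round needs at most $x$ paths, and all rounds together at most $2|B|$. The state has at most $|F|+2x(h+2w)\le3|F|+8t<\beta^2n$ vertices, and no vertex needs more than $5D$ children. Hence Lemma~\ref{lem:rollback} applies throughout, and finally embeds the rest of $F$.
\end{proof}

\section{Lower bounds and a reduction}\label{sec:roadmap}

Since $\sum_i(d_i-1)=n-2$, we have $f_T(k)\ge k+2$. The edges meeting a set $S$ form a forest on $S\cup N_T(S)$, and at most $|S|$ of them lie inside $S$. Therefore
\begin{equation}\label{eq:NS}
\sum_{v\in S}(\deg v-2)\le|N_T(S)|\le\sum_{v\in S}\deg v.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(b)]
Suppose that $G$ contains such a tree. By \eqref{eq:NS}, there is a set $S$ of size $k\ge1$ with $k\le n-|\Gamma(S)\setminus S|\le n\e^{-(1+\eps)pk}$. In particular $k\le m=o(n)$. Fix a $k$-set $S$ for such a $k$, and note that $1-p\ge\e^{-(1+\eps/2)p}$.

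If $pk\le10/\eps$, the binomial variable $|\Gamma(S)\setminus S|$ must exceed its mean, which is at most $dk$, by $\Omega_\eps(dk)$. This has probability at most $n^{-2k}$. Otherwise, the number of vertices outside $S\cup\Gamma(S)$ must be at most half of its mean $\mu$, where
\[
\mu\ge\tfrac n2\e^{-(1+\eps/2)pk}\ge\tfrac k2(n/k)^{\eps/4}.
\]
This has probability at most $\e^{-\mu/8}\le(\e n/k)^{-2k}$. A union bound finishes the proof.
\end{proof}

Call an $n$-vertex tree $T$ \emph{admissible} if $\Delta(T^\circ)\le\Lambda$ and
\begin{equation}\label{eq:adm}
n-|N_T(S)|\ge n\e^{-(1-\eps)p|S|}\qquad\text{for all }S\subseteq V(T).
\end{equation}
Taking $|S|=1$ shows that $\Delta(T)\le(1-\eps)d$.

\begin{theorem}\label{thm:admissible}
Let $G'\sim G(n,\eps p)$ be independent of $G$. Whp $G\cup G'$ contains all admissible trees.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(a)]
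The graph $G\cup G'$ can be coupled to lie inside $G(n,(1+\eps)p)$. After rescaling $\eps$ and $p$, it suffices to show that $\rho(T)\le(1-2\eps)d$ implies \eqref{eq:adm}. Let $|S|=k\ge1$. Then $f_T(k)\ge n\e^{-(1-2\eps)pk}$ and, by \eqref{eq:NS},
\[
n-|N_T(S)|\ge\max\{f_T(k)-2k,\,k\}\ge f_T(k)/3.
\]
This suffices if $\eps pk\ge2$. Otherwise $f_T(k)-n\e^{-(1-\eps)pk}\ge\eps\e^{-2/\eps}dk\ge2k$, which also suffices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C_1$ be the constant of Theorem~\ref{thm:sharp} for $\eps=1/2$, and put $C=4C_1^2$. The term $k=1$ shows that $\Delta(T)\le\rho(T)+2$. So Theorem~\ref{thm:sharp}(a), applied at density $p/C_1$, gives the first assertion, and hence the upper bound on $p_c(\cF)$. For the lower bound on each $p_c(\{T\})$, use connectivity if $\rho(T)\le2C_1\ln n$. Otherwise use Theorem~\ref{thm:sharp}(b) at density $\min\{\rho(T)/(2n),1/C_1\}$.
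\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Delta}]
For $T\in\cT_{n,\Delta}$, use $f_T(k)\ge n-(\Delta-1)k$ when $k\le n/\Delta$, and $f_T(k)\ge k$ otherwise. Both resulting bounds are largest at $k=n/\Delta$, so $\rho(T)\le\Delta\ln\Delta$. On the other hand, $\cT_{n,\Delta}$ contains a caterpillar with $k=\lceil(n-2)/(\Delta-1)\rceil$ non-leaves. It has $f_T(k)=k+2$, so $\rho(T)\ge(1-o(1))\Delta\ln\Delta$ when $1\ll\Delta\ll n$. Now apply Theorems~\ref{thm:main} and~\ref{thm:sharp}, and use monotonicity for $\Delta>n/\ln n$.
\end{proof}

\begin{proposition}\label{prop:example}
If $\ln n\ll d\le n^{1/3}$, there is an $n$-vertex tree $T$ with $\rho(T)\le(0.9+o(1))d$ which whp is not contained in $G$.
\end{proposition}

\begin{proof}
Put $a=\lfloor0.9d\rfloor$, $b=\lfloor0.9d/\ln d\rfloor$ and $g=\lceil n/(ab)\rceil$. Give each vertex of a $g$-vertex path $a$ children, and attach the remaining vertices to these children as leaves, at most $b$ to each. Then $n-f_T(k)\le\min\{ka,ga+kb\}$. For $k\le n\sqrt{\ln d}/d$ this bound is $o(n)$, so the $k$th term in $\rho(T)$ is at most $(1+o(1))a$. From there up to $k=(1-1/\ln d)n/b$, we have $f_T(k)\ge n/(2\ln d)$, and the term is $o(d)$. For larger $k$, it is at most $(1+o(1))b\ln b$. This bounds $\rho(T)$.

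A copy of $T$ gives a $g$-set $S$ within distance two of every vertex. Whp all $g$-sets have $|S\cup\Gamma(S)|\le1.3m$, since all degrees are $(1+o(1))d$. Fix $S$ and expose its edges. If this bound holds, each vertex outside $S\cup\Gamma(S)$ independently has no neighbour in $\Gamma(S)$ with probability at least $d^{-1.4}$. Finally, $\binom ng\exp(-nd^{-1.4}/2)=o(1)$.
\end{proof}

\section{Domination via short paths}\label{sec:dom}

\subsection{Paths of nearly optimal length}

\begin{lemma}\label{lem:short}
Whp the following holds for all distinct classes $W,W'$ and all $2\le r\le50R$. Let $A,X\subseteq Z$ be disjoint and non-empty, and put $x=|X|$. If
\[
|A|\le x\le\beta^3n/r,\qquad|Z|\le5rx\le D|A|,\qquad|A|D^r\ge rn\ln(n/x),
\]
then $G$ has a path of length $r$ from $A$ to $X$ with all internal vertices in $(W\cup W')\setminus Z$.
\end{lemma}

\begin{proof}
We may assume that $|Z|=5rx$. Put $r'=r-1$ and $U'=X$ if $x>\sigma$. Otherwise, put $r'=r-2$ and $U'=\Gamma(X)\cap W'\setminus Z$. Let $U$ be the set of ends of paths of length $r'$ that start in $A$ and continue in $W\setminus Z$. An edge between $U$ and $U'$ gives the required path, and both sets are determined without exposing any pair between them.

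Under (G1) and (G2), Lemma~\ref{lem:growth} gives $|U|\ge\min\{|A|D^{r'},\beta^2n\}$, and also $|U'|\ge Dx$ if $x\le\sigma$. Hence
\[
p|U||U'|\ge\min\{p|A|D^{r-1}x,\ \beta^2d|U'|\}\ge100rx\ln(n/x).
\]
For the first term we used $p\ge D/(\beta n)$. For the second, $r\ln(n/x)$ is at most $300\ln n$ if $x>\sigma$, and at most $(\ln n)^2$ in any case. For fixed $A,X,Z$, the probability that $p|U||U'|$ is this large and no edge joins $U$ to $U'$ is at most $(n/x)^{-100rx}$. There are at most $(3\e n/|Z|)^{|Z|}\le(n/x)^{5rx}$ triples $(A,X,Z)$, and $\sum_{r,x}(n/x)^{-95rx}=o(1)$.
\end{proof}

From now on, $G$ is a fixed graph satisfying Lemmas~\ref{lem:random} and~\ref{lem:short}.

\subsection{Dominating a prescribed set}

An embedding of a rooted tree with marked vertices \emph{serves} a set $B$ if the unused vertices of $B$ are adjacent to the images of distinct marked non-root vertices. Put $q=100\Lambda$. For $j\in\mathbb N$ and real $k\ge1$, call the pair $(j,k)$ \emph{ample} if
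\begin{equation}\label{eq:ample}
kD^{j+1}\ge q(j+1)^2n\ln d.
\end{equation}
For example, $(1,k)$ is ample whenever $k\ge\beta m$.

\begin{proposition}\label{prop:serve}
Let $(j,k)$ be ample, $j\le R$ and $|B|\le k$. Let $T$ be a small rooted tree with at least $10^6j^2k$ disjoint $j$-slots, whose root is embedded outside eleven given classes. Then the embedding extends to $T$ within these classes so that it serves $B$.
\end{proposition}

The next lemma either finishes the task or finds many long slots.

\begin{lemma}\label{lem:reduce}
Let $(j,k)$ be ample, $j\le40R$, $|B|\le k$ and $\lambda\in\mathbb N$. For $i\ge j$, put
\[
k_i=kq^{j-i},\qquad\lambda_i=\max\{\lambda,20i\},\qquad N_i=10^4i\lambda_ik_i.
\]
Let $T$ be a small rooted tree with at least $N_j$ disjoint $j$-slots, whose root is embedded outside four given classes. Then, for some $i\in[j,j+R]$, the embedding extends within these classes to a subtree serving all but at most $2\lfloor k_i\rfloor$ vertices of $B$. Moreover, if $k_i\ge1$, some subtree whose only embedded vertex is its root has at least $600ik_i$ disjoint $\lambda_i$-slots.
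\end{lemma}

\begin{proof}
Put $T_j=T$. Given a tree $T_l$ with at least $N_l$ disjoint $l$-slots, where $k_l\ge1$, split it by Lemma~\ref{lem:split}(b) into an upper part $T_l'$ and a lower part $T_{l+1}$. Apply Lemma~\ref{lem:dichotomy} with $\lambda_l$ to the slots of $T_l'$. In case (II), the spines contain at least $600lk_l$ disjoint $\lambda_l$-slots, and we stop with $i=l$.

In case (I), the antichain has at least $150lk_l$ members. At most one of them starts at an ancestor of the root of $T_{l+1}$ or at that root. Choose $\lceil10lk_l\rceil$ others, and call them \emph{tokens of level $l$}. If $k_{l+1}<1$, stop with $i=l+1$. Otherwise, by Lemma~\ref{lem:split}(c), $T_{l+1}$ has at least $N_l/(16\Lambda)\ge N_{l+1}$ disjoint $(l+1)$-slots, and we continue. Since $q^R>n$, we stop with $i\le j+R$.

Embed $T_j'\cup\dots\cup T_{i-1}'$ in one class, omitting the descendants of the first vertices of the tokens. Discard the used vertices from $B$, and let $W,W'$ be two further classes. For $b\in B$, a \emph{route} to $b$ is a set $\{\theta,z_1,\dots,z_l\}$, where $\theta$ is a token of level $l$, the $z$'s lie in $W\cup W'$, and $az_1\dots z_lb$ is a path. Here $a$ is the image of the parent of the first vertex of $\theta$; we call it the \emph{base} of $\theta$. Let $\cR_b$ consist of all routes to $b$ and of $2\lfloor k_i\rfloor$ dummy singletons common to all $b$. If these families have disjoint representatives, we embed the chosen tokens along their routes, complete $T_j'\cup\dots\cup T_{i-1}'$ in the fourth class, and are done.

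Otherwise take $X,\cM_1,\cM_2$ from Lemma~\ref{lem:haxell}, and put $x=|X|$. All dummies lie in $\cM_1\cup\cM_2$, so $x>k_i$. Thus $k_{l+1}<x\le k_l$ for some $j\le l<i$. Put $r=l+1\le41R$. Each of $\cM_1,\cM_2$ uses each token at most once. Hence the set $Z_0$ of host vertices in their routes satisfies
\[
|Z_0|\le2rx+2\sum_{l'\ge l+2}11(l')^2k_{l'}\le2rx+44(r+1)^2k_{l+1}/q\le3rx.
\]
At least $4rk_l$ tokens of level $l$ do not occur in $\cM_1\cup\cM_2$. Among their bases, choose a set $A$ of size $\min\{x,\lceil4rk_l/\Lambda\rceil\}$. Then $|A|\ge k_{l+1}$ and $D|A|\ge5rx$. Also $rx\le(j+1)k\le\beta^3n$. Since $D\ge4q$, \eqref{eq:ample} gives $k_{l+1}D^r\ge r^2n\ln d$. In particular $\ln(n/x)\le r\ln d$, and so $|A|D^r\ge rn\ln(n/x)$. Lemma~\ref{lem:short}, with $Z=Z_0\cup A\cup X$, now gives a route to $X$ disjoint from all members of $\cM_1\cup\cM_2$. This is a contradiction.
\end{proof}

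\begin{proof}[Proof of Proposition~\ref{prop:serve}]
As soon as all of $B$ is served, we complete the embedding in one more class by Lemma~\ref{lem:extend}(a). Apply Lemma~\ref{lem:reduce} with $\lambda=1$. If $k_i\ge1$, split the resulting subtree into two parts, each with at least $150ik_i$ disjoint $20i$-slots. Embed the upper part by Lemma~\ref{lem:cover}(a) with $h=i+3$, using the last $2h+1$ vertices of each slot. The pair $(i,k_i)$ is ample, so at most $n/D^{i+3}\le k':=k_i/d^2$ vertices remain unserved.

If $k'\ge1$, then $(20i,k')$ is ample and $20i\le40R$. The lower part has more than $10^4\cdot20i\cdot40Rk'$ slots, so Lemma~\ref{lem:reduce} applies to it with $\lambda=2R+1$. If any vertices are still unserved, it leaves at least twice as many $(2R+1)$-slots. Lemma~\ref{lem:cover}(a) with $h=R$ serves them all, since $n/D^R<1$. Different stages use different marked vertices, and at most $4+1+4+1+1$ classes are needed.
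\end{proof}

\subsection{Towards Hall's condition}

Suppose that the marked vertices of an embedded forest have non-negative weights. Let $w(X)$ be the total weight of those whose images have a neighbour in $X$. The next lemma holds in any host graph.

\begin{lemma}\label{lem:deficiency}
Let $1\le x\le b$ be integers, and suppose that $w(X)\ge4b$ for every set $X$ of $x$ unused vertices. Then there is a set $B$ of fewer than $x$ unused vertices such that $w(B\cup X)-w(B)\ge2|X|$ for every set $X$ of at most $b$ unused vertices outside $B$.
\end{lemma}

\begin{proof}
Among sets of fewer than $x$ unused vertices, let $B$ maximise $g(B)=2|B|-w(B)$. If $|B\cup X|<x$, then $g(B\cup X)\le g(B)$ by this choice. Otherwise $g(B\cup X)\le0\le g(B)$.
\end{proof}

\begin{lemma}\label{lem:absorber}
A small tree with at least $10^7t$ marked vertices can be embedded in twelve classes so that every set $X$ of at most $t$ unused vertices has at least $|X|$ neighbours among the images of marked vertices.
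\end{lemma}

\begin{proof}
Root the tree and split it into two parts, each with at least $10^6t$ marked non-root vertices. Embed the upper part in one class. As $G$ is $t$-joined, Lemma~\ref{lem:deficiency} applies with unit weights and $x=b=t$. Serve the resulting set $B$ with the lower part, using Proposition~\ref{prop:serve} with $(j,k)=(1,t)$. The upper part supplies the neighbours of $X\setminus B$, and the lower part those of $X\cap B$.
\end{proof}

For the rest of the paper, $T$ is an admissible tree and $\nu=|T^\circ|$. A \emph{stem} is a vertex adjacent to a leaf of $T$. Let $P$ be the set of stems, and put $s=|P|$. For $S\subseteq P$, let $\ell(S)$ be the number of leaves adjacent to $S$. Every leaf of $T^\circ$ is a stem.

\section{Trees with many inner vertices: stars and linking systems}\label{sec:large}

Here we prove Theorem~\ref{thm:admissible} for trees with $\nu>\gamma n$. We take $\beta=\beta_2$.

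\subsection{Filling a set with paths}

\begin{theorem}[{\cite[Theorem~2, case $\psi=1$]{CLZ}}]\label{thm:link}
There is an absolute constant $C_0$ with the following property. Let $N=(k+1)w$ with $k\ge50\ln N/\ln\ln N$, and fix disjoint $w$-sets $\mathbf a,\mathbf b\subseteq[N]$. Whp, for every bijection $\pi:\mathbf a\to\mathbf b$, the graph $G(N,C_0\ln N/N)$ has disjoint paths of length $k$ joining each $v\in\mathbf a$ to $\pi(v)$.
\end{theorem}

Adapting a term from~\cite{Mon19}, call $U$ a \emph{matchmaker} if $|U|\le5000t$ and $|\Gamma(X)\cap U|\ge|X|$ for all $X$ with $|X|\le t$. Two disjoint sets of equal size $w$, each containing a matchmaker, are joined by a perfect matching. Indeed, Hall's condition for a set $X$ follows from one matchmaker if $|X|\le t$. Otherwise $X$ has fewer than $t$ non-neighbours on the other side, and we apply the other matchmaker to them.

\begin{lemma}\label{lem:matchmakers}
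Every class contains at least $\beta n/(30t)$ disjoint matchmakers.
\end{lemma}

\begin{proof}
Colour the class uniformly at random with $\lfloor\beta n/(10t)\rfloor\le d$ colours. A given vertex has at least $1000pt$ neighbours of each colour in expectation. So it has fewer than $500pt$ of some colour with probability at most $d^{-10}$. Each such event is mutually independent of all but at most $4d^2$ others. By the local lemma~\cite[Corollary~5.1.2]{AS}, some colouring avoids them all. At least half of the colour sets $U$ have size at most $5000t$. If $|X|\le t$ and $|\Gamma(X)\cap U|<|X|$, then $X\cup(\Gamma(X)\cap U)$ spans at least $250pt|X|$ edges, contradicting (G4).
\end{proof}

Fix such matchmakers in one class, and put $\alpha=\lceil t/\beta^8\rceil$ and $k=\lfloor\beta^3n/(100\alpha)\rfloor$. Using vertices of a second class, enlarge two matchmakers to disjoint $2\alpha$-sets $\mathbf a,\mathbf b$, and enlarge their union to a set $V^*$ of size $2\alpha(k+1)$. We have $k\ge50\ln n/\ln\ln n$, because $d/\ln d\ge C\ln n/(2\ln\ln n)$. Hence whp $G'[V^*]$ satisfies the conclusion of Theorem~\ref{thm:link}. This event does not depend on $T$, and we assume that it holds. The next construction, which passes through $V^*$ more than once, is adapted from~\cite[Section~5]{CLZ}.

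\begin{lemma}\label{lem:fill}
Let $j\ge0$, and let $U$ be a set of $(2j+1)\alpha$ vertices outside $V^*$ that contains $j+1$ disjoint matchmakers. For any distinct $x_1,y_1,\dots,x_\alpha,y_\alpha\notin U\cup V^*$, the graph $G\cup G'$ has $x_iy_i$-paths with $2(j+k)+5$ vertices whose interiors partition $U\cup V^*$.
\end{lemma}

\begin{proof}
Partition $U$ into $U_0=\{u_1,\dots,u_\alpha\}$ and $2\alpha$-sets $U_1,\dots,U_j$, each of the $j+1$ parts containing a matchmaker. Take perfect matchings between consecutive sets in the sequence $\{x_1,\dots,x_\alpha\}\cup U_0$, $U_1,\dots,U_j,\mathbf a$. They lead from each vertex $v$ of the first set to a vertex $a(v)\in\mathbf a$. Also match each $v\in\{y_1,\dots,y_\alpha\}\cup U_0$ to a vertex $b(v)\in\mathbf b$. Within $V^*$, link $a(x_i)$ to $b(u_i)$ and $a(u_i)$ to $b(y_i)$.
\end{proof}

\subsection{Decomposing the tree}

We define subtrees $T^0\subseteq\Sigma\subseteq T^+\subseteq T$, a set $H\subseteq V(\Sigma)$ and an integer $a$, and write $F=T-V(T^+)$. If $s<t/\beta^4$, take $H=P$, $\Sigma=T^\circ$, $T^+=T$ and $a=0$, and let $T^0$ be a single stem.

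Suppose that $s\ge t/\beta^4$. Repeated use of Lemma~\ref{lem:split}(a) gives at least $s/(3\cdot10^7t)$ edge-disjoint subtrees of $T^\circ$, each with at least $10^7t$ stems. Let $M$ be a set of $10^7t$ stems in the smallest one, and let $T^0$ be the minimal subtree containing $M$. Then $|T^0|\le\beta^3n/10$. Let $H'$ consist of $h=\lceil t/\beta^2\rceil$ vertices of largest degree in $T$, and let $a$ be their least degree, so that $2\le a\le2n/h$. Put $H=H'\cup M$, and let $\Sigma$ be the minimal subtree containing $H$. For each $v\in H$, \emph{postpone} $a$ of its neighbours outside $\Sigma$, or all of them if there are fewer. If $v\in M$, include a leaf among these. Obtain $T^+$ from $\Sigma$ by adding all neighbours of $H$ that are not postponed.

Root $T$ in $T^0$. Every vertex has at most $a$ children in $F$. The tree $\Sigma$ has at most $|H|\le2h$ leaves, so the $\Sigma$-degrees in $H'$ sum to at most $4h$. Hence at least $(a-4)h$ vertices are postponed, and $F$ contains at least this many leaves of $T$. It also contains at least $s-|H|\ge4h$ of them. Thus the number $\ell_F$ of leaves of $T$ in $F$ satisfies
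\begin{equation}\label{eq:leavesF}
\ell_F\ge ah/2\ge10^4at.
\end{equation}

In both cases, call a vertex of $\Sigma$ \emph{plain} if it lies outside $T^0\cup H$ and has degree two in $\Sigma$. At most $z:=2t/\beta^4$ vertices of $\Sigma$ outside $T^0$ are not plain, and the plain vertices form at most $z$ paths. Let $y$ be the number of plain vertices. If $y<\beta^3n/2$, put $\Sigma'=\Sigma$.

Otherwise let $L$ be the largest odd integer not exceeding $y/(\alpha+z)$. Then $L=2(j+k)+5$ for some $0\le j\le n/\alpha$. There are at least $y/L-z\ge\alpha$ disjoint paths consisting of $L$ plain vertices. Obtain $\Sigma'$ by deleting the interiors of $\alpha$ of them. At most $y-\alpha(L-2)\le nz/\alpha+4\alpha\le3\beta^4n$ plain vertices remain. In either case, $\Sigma'$ is a small forest.

\subsection{The embedding}

Embed $T^0$, using Lemma~\ref{lem:absorber} with marked set $M$ if $s\ge t/\beta^4$. Extend the embedding to $\Sigma'$ by Lemma~\ref{lem:extend}(a). These steps avoid the two classes containing $V^*$ and the matchmakers.

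Next we embed the vertices of $T^+-V(\Sigma)$ in $V_0$ by Hall's theorem. For $S\subseteq H$, let $c(S)$ count those adjacent to $S$. If $p|S|\le\eps/2$, Hall's condition follows from \eqref{eq:E2}. Otherwise put $x=\e^{-(1-\eps/10)p|S|}\le\e^{-\eps/4}$. By (G3), the image of $S$ has at least $(1-x-10^5\beta)n$ neighbours in $V_0$. Every non-leaf of $T$ in $T^+-V(\Sigma)$ has a child in $F$, so $n-c(H)=|\Sigma|+|F|\ge\nu/2$. Together with \eqref{eq:adm}, this gives
\[
1-c(S)/n\ge\max\{x^{1-\eps/2},\gamma/2\}\ge x+10^5\beta,
\]
as required. For the last step, use the second term if $x\le\gamma/4$ and the first otherwise.

If paths were deleted, exactly $(2j+1)\alpha+|F|$ unused vertices lie outside $V^*$. By Lemma~\ref{lem:matchmakers}, they include at least $j+1+a$ disjoint matchmakers. By \eqref{eq:leavesF}, we can choose $U$ among them as in Lemma~\ref{lem:fill}, avoiding $a$ of the matchmakers. That lemma embeds the deleted paths.

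In either case, $T^+$ is now embedded, and we are done if $s<t/\beta^4$. Otherwise the set $W$ of unused vertices has size $|F|$ and contains $a$ disjoint matchmakers. So $|\Gamma(X)\cap W|\ge a|X|$ for $|X|\le t$, while $|\Gamma(X)\cap W|\ge|F|-3t$ for $t<|X|\le2t$. By \eqref{eq:leavesF}, Lemma~\ref{lem:rollback} applies with $A=V(G)$, $\tau=t$ and $N=|F|-\ell_F$. It embeds all vertices of $F$ except the leaves of $T$, ending in a good state.

It remains to check Hall's condition for these leaves. Let $S$ be a set of their stems. If $|S|\le t$, the condition holds because the state is good. Otherwise the set $X$ of unused vertices with no neighbour in the image of $S$ has size below $t$. By Lemma~\ref{lem:absorber}, at least $|X|$ vertices of $M$ have images adjacent to $X$. They lie outside $S$, and each has a leaf in $F$. So $S$ has at most $\ell_F-|X|$ leaves in $F$, which is the number of unused neighbours of its image. This completes the embedding.

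\section{Trees with few inner vertices: domination and covering}\label{sec:small}

We now prove Theorem~\ref{thm:admissible} for trees with $\nu\le\gamma n$. We take $\beta=\beta_1$, so $T^\circ$ is small. Note that $s\ge n/(2d)$. The following cases are exhaustive:
\[
\begin{array}{llll}
\text{Case 1:}&s\ge t/\beta,\ \ \nu<1000s;\qquad&\text{Case 3a:}&s\ge t/\beta,\ \ \nu\ge1000s;\\
\text{Case 2:}&s<t/\beta,\ \ \nu<m(\ln d)^2;\qquad&\text{Case 3b:}&s<t/\beta,\ \ \nu\ge m(\ln d)^2.
\end{array}
\]
Put $b=t$ in Case~2, and $b=\lceil\beta\nu\rceil$ otherwise. Then $t\le b\le\gamma n$ and
\begin{equation}\label{eq:b}
n(b/n)^{1-\eps/2}\ge\nu+10b.
\end{equation}
Indeed, $(n/b)^{\eps/2}$ is at least $d^{\eps/3}$ in Case~2, and at least $\gamma^{-\eps/2}\ge1/\beta+10$ otherwise.

Mark the stems and weight each by its number of leaves. This defines $w(X)$ for any partial embedding. The host graph is $G\cup G'$ in Case~2, and $G$ in the other cases.

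\begin{lemma}\label{lem:leaves}
An embedding of $T^\circ$ extends to $T$ provided that
\begin{enumerate}[\normalfont(H1)]
\item the image of every set $S$ of at most $\sigma$ stems has at least $\ell(S)$ unused neighbours, and
\item $w(X)\ge|X|$ for every set $X$ of at most $b$ unused vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S\subseteq P$ with $|S|>\sigma$, and let $X$ be the set of unused vertices with no neighbour in its image. Hall's condition for $S$ says that $|X|\le\ell(P\setminus S)$. If $|X|\le b$, this follows from (H2). Otherwise $x=|X|/n$ satisfies $x\le\e^{-(1-\eps/10)p|S|}\le\e^{-\beta/2}$ by (G3). So \eqref{eq:adm} gives
\[
\ell(P\setminus S)=n-\nu-\ell(S)\ge nx^{1-\eps/2}-\nu.
\]
The concave function $x^{1-\eps/2}-x$ is at least $\nu/n$ at $x=b/n$ by \eqref{eq:b}, and at $x=\e^{-\beta/2}$ because $\gamma\ll\beta$. The same holds in between, and the condition follows.
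\end{proof}

By \eqref{eq:E2}, (H1) holds for every embedding that avoids $V_0$. This covers Cases~1 and~2.

\subsection{Case 1: many stems}

Embed $T^\circ$ by Lemma~\ref{lem:absorber}. This gives (H2) for $|X|\le t$. For larger $X$, we have $w(X)\ge s-t\ge b$, since $G$ is $t$-joined.

\subsection{Case 2: close to the domination number}

Call a stem \emph{rich} if it has at least $\ln d$ leaves. The set $S$ of rich stems satisfies $n-\ell(S)\le\nu+s\ln d\le2m(\ln d)^2$. So $|S|\ge(1+\eps)m$ by \eqref{eq:adm}. Root and split $T^\circ$ so that the lower part has between $\eps m/5$ and $2\eps m/5$ rich non-root vertices. In the upper part $T'$, choose a set $M$ of $\lceil(1+\eps/2)m\rceil$ rich stems.

The tree $T'$ has $O(m)$ leaves and at most $m(\ln d)^2$ vertices. It is therefore a subdivision of a tree on $O(m)$ vertices. Choosing that tree, the lengths of the subdivided edges and the set $M$ shows that $(T',M)$ has $\exp(O(m\ln\ln d))$ possible isomorphism types. Before exposing $G'$, fix for each type one embedding into a class of $G$.

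Put $x=\lceil\beta m\rceil$. We claim that whp, for every type, every set $X$ of $x$ unused vertices has at least $\eps m/4$ neighbours in the image of $M$ in $G\cup G'$. Otherwise some subset $S'$ of this image with $|S'|\ge(1+\eps/4)m$ sends no edge to $X$. By (G3), fewer than $t$ vertices outside $S'$ have no $G$-neighbour in $S'$. So $G$ leaves at most $2^{|M|+t}$ possible pairs $(S',X)$ per type. Each has no edge in $G'$ with probability at most $\e^{-\eps pmx}\le d^{-\eps\beta m}$. A union bound proves the claim.

Thus $w(X)\ge\eps m\ln d/4\ge4b$ for all such $X$, and Lemma~\ref{lem:deficiency} gives a set $B$ with $|B|<x$. Serve $B$ with the lower part, using Proposition~\ref{prop:serve} with $(j,k)=(1,x)$. Then (H2) holds: the upper part accounts for $X\setminus B$, and the lower part for $X\cap B$.

\subsection{Case 3: covering by bare paths}

Now the stems may be too few to dominate the graph, and we cover the badly dominated vertices by $T^\circ$ itself. The difficulty is that these vertices can fill whole neighbourhoods.

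\subsubsection*{Step 1: reserving pieces of the tree}
By Lemma~\ref{lem:split}(a), $T^\circ$ is the union of two trees $T^a,T^b$ sharing one vertex, each with at least $s/4$ other stems. Assume that $|T^b|\ge\nu/2$, and root $T^\circ$ at the shared vertex. Call a non-root vertex of $T^b$ \emph{plain} if it is not a stem and has exactly one child. At most $2s+1$ vertices of $T^b$ are not plain, and the plain ones form at most $2s+1$ downward paths. Put $L=10$ in Case~3a and $L=\lceil10\ln d\rceil$ in Case~3b. Then some family $\cP$ of disjoint downward paths, each consisting of $L$ plain vertices, covers at least $\nu/2-(2s+1)L\ge\nu/4$ vertices.

Apply Lemma~\ref{lem:dichotomy} to $\cP$ with $\lambda=3R$, and define disjoint \emph{pieces} according to the outcome.
\begin{enumerate}[(I)]
\item A piece consists of the descendants of the first vertex of a member of the antichain. This vertex is its \emph{end}. All paths of $\cP$ in the piece are \emph{useful}.
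\item A piece consists of the spine of a chain and all branches leaving the spine at its internal vertices. Its \emph{ends} are the two ends of the spine. The first $R$ paths of the chain are \emph{useful}.
\end{enumerate}
The \emph{capacity} of a piece is the number of vertices on its useful paths. It is at most $24RL\le800\ln n\le800\beta\nu$, and the total capacity is at least $\nu/48$. So we can divide the pieces into $\lceil20/\eps\rceil$ groups, each of capacity at least $\eps\nu/2000$.

Put $\kappa=p^{-1}\ln(n/b)$ and $k^*=\lfloor(1+\eps/2)\kappa\rfloor$. Let $P^*$ consist of the $k^*$ stems with the most leaves, or of all stems if $s<k^*$. By \eqref{eq:adm} and \eqref{eq:b}, $\ell(P\setminus P^*)\ge10b$. Some group contains at most $\eps k^*/10$ stems of $P^*$, while its other stems carry at most $\ell(P\setminus P^*)/2$ leaves. \emph{Reserve} the pieces of such a group.

In Case~3b, also put $J=\lceil\ln d\rceil$ and $k=n/D^{J-1}$. If $k\ge1$, reserve the lower part $T''$ of a split of $T^a$ with between $n/d^2$ and $2n/d^2$ non-root stems. These stems carry at most $2n/d\le b$ leaves.

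\subsubsection*{Step 2: the main forest}
Embed all of $T^\circ$ except the non-end vertices of the reserved pieces and the non-root vertices of $T''$. For this we use Lemma~\ref{lem:extend}(a), in Case~3a after first embedding $T^a$ by Lemma~\ref{lem:absorber}.

Let $X$ be a set of $b$ unused vertices. By (G3), at most $(1+\eps/8)\kappa$ embedded stems have no neighbour in $X$. Together with the stems of $P^*$ in reserved pieces, they number at most $k^*$, so they carry at most $\ell(P^*)$ leaves. Hence $w(X)\ge\ell(P\setminus P^*)/2-b\ge4b$. Let $B$ be the set given by Lemma~\ref{lem:deficiency} with $x=b$.

\subsubsection*{Step 3: dead vertices}
Start with $Q=\varnothing$. As long as some vertex outside $Q$ has at least $50\beta d$ neighbours in $Z:=B\cup Q\cup\Gamma(Q)$, add it to $Q$. Consider any moment at which $|Q|\le\sigma$. By (G2), there are at most $3\beta d|Q|$ pairs $(v,u)$ such that $v\in Q$ and $u$ is adjacent both to $v$ and to an earlier vertex of $Q$. Each vertex of $B\cup Q$ is a neighbour without this property for at most one $v$. So $50\beta d|Q|\le3\beta d|Q|+|B|+|Q|$. It follows that the process stops with
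\[
|Q|\le\nu/D\le\sigma/2.
\]
Call the vertices of $Q$ \emph{dead}, and all others \emph{live}. A \emph{trimmed class} is a class with $Z$ removed. It is a pool, and every live vertex is an anchor of it.

At most $|Q|$ reserved pieces have an end embedded on a dead vertex. Embed them completely by Lemma~\ref{lem:extend}, using two classes. Their capacity is at most $800\nu\ln n/D\le\beta\nu$. Divide the other reserved pieces into \emph{bulk} and \emph{finishing} pieces, each kind with total capacity at least $\eps\nu/5000$. There are at least $100\nu/D$ finishing pieces. We shall also use that $n/D^3\le\nu/D$.

\subsubsection*{Step 4 (Case 3b only): vertices that are hard to reach}
Set aside a class $W_0$, and call the currently unused live vertices of $B\cup W_0$ \emph{candidates}. In outcome (II), put $E=\varnothing$. In outcome (I), let $A$ be the set of images of the ends of the finishing pieces, and set aside two trimmed classes $W,W'$. An \emph{approach} to a candidate $v$ is a path $az_1\dots z_6$ with $a\in A$, all $z_i\in W\cup W'$, and $z_6$ adjacent to $v$. A set $X$ of candidates is \emph{blocked} if some set of at most $2|X|$ vertices of $A$ and at most $12|X|$ vertices of $W\cup W'$ meets all approaches to $X$.

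No blocked set has size between $n/D^3$ and $|A|/3$. Indeed, apply Lemma~\ref{lem:growth} with $r=3$, avoiding the blocking set, to $|X|$ unblocked vertices of $A$ in $W$ and to $X$ in $W'$. Both sets of ends have size at least $t$, and an edge between them gives an approach. Let $E$ be a maximal blocked set of size below $n/D^3$, possibly empty. Disjoint unions of blocked sets are blocked, so
\begin{equation}\label{eq:unblocked}
\text{no non-empty blocked set of size at most $5\nu/D$ is disjoint from $E$.}
\end{equation}

In both outcomes, put $Q_0=Q\cup E$, so $|Q_0|\le2\nu/D\le\sigma$. Let $Q_{i+1}$ consist of the vertices of $Q_i$ with at least $50\beta d$ neighbours in $Q_i$. By \eqref{eq:E1}, $|Q_{i+1}|\le|Q_i|/D$, and so $|Q_J|\le k$. If $k<1$, then $Q_J$ is empty. Otherwise $J\le R$ and $(J,k)$ is ample. By Lemma~\ref{lem:split}(c), $T''$ has at least
\[
nd^{-2}(4\Lambda)^{1-J}=kd^{-2}\big(D/(4\Lambda)\big)^{J-1}\ge10^6J^2k
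\]
disjoint $J$-slots. Embed $T''$ by Proposition~\ref{prop:serve} so that it serves $Q_J$.

\subsubsection*{Step 5: keeping vertices for leaves}
In Case~3a, put $Q_J=\varnothing$. Join each leaf of $T$ whose stem is embedded to the unused neighbours of the image of that stem. The set $V_0$ is still unused. So by \eqref{eq:E2} and Hall's theorem, the leaves of the stems embedded on dead vertices can be matched into $V_0$. By Step~4, another matching covers exactly the unused vertices of $Q_J$ on the host side. By the Mendelsohn--Dulmage theorem, the union of the two contains a matching that does both jobs. Let $Y\subseteq V_0\cup Q_J$ be its set of host vertices. We keep $Y$ unused. Note that it avoids all trimmed classes.

\subsubsection*{Step 6 (Case 3b only): segments}
For $i<J$, every $v\in Q_i\setminus Q_{i+1}$ has at least $50\beta d$ neighbours in $W_0\setminus Q_i$. By \eqref{eq:E1} and Hall's theorem, we can give each such $v$ that is unused and outside $Y$ two of these neighbours as children, with no child given twice. All children are unused and outside $Y$. We obtain a forest of full binary trees of height at most $J$, with at most $2|Q_0|$ leaves, all in $W_0\setminus Q_0$.

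Repeatedly remove from this forest an isolated vertex, or a path between two leaves through a root. This partitions it into at most $4\nu/D$ paths, called \emph{segments}. Each has at most $2J+1$ vertices, and its ends are candidates outside $E$. Every vertex of $Q_0$ is now used, in $Y$, or on a segment.

\subsubsection*{Step 7: covering}
Let $B'$ consist of the unused live vertices of $B$ that are neither in $Y$ nor on a segment. The useful paths of the bulk pieces contain at least $\eps\nu/10^5\ge2b$ disjoint $8$-vertex paths avoiding the ends. Apply Lemma~\ref{lem:cover}(b) to $B'$ with $h=3$, in a trimmed class. In outcome (I), the forest consists of the bulk pieces. In outcome (II), it consists of their spines, from the upper end to the last useful vertex. At most $n/D^3$ vertices of $B'$ remain unused.

In Case~3b, regard each of these as a one-vertex segment. There are now at most $5\nu/D$ segments, and we embed a different finishing piece through each. In outcome (I), \eqref{eq:unblocked} and Lemma~\ref{lem:haxell} give disjoint approaches to one chosen end of each segment. An approach starts at the image of the end of a finishing piece. This end is the first vertex of a path of $L\ge2J+8$ plain vertices. Embed an initial part of that path along the approach and then along the segment. In outcome (II), place the segment on the $2R$th path of the chain of a finishing piece.

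In both Case~3a and Case~3b, in outcome (II), every unembedded interval of a spine has at least $2R$ vertices, and its two neighbours on the spine have live images. Fill these intervals by Lemma~\ref{lem:extend}(b) in a trimmed class. In either outcome, every embedded vertex with an unembedded child in $T^\circ$ now has a live image. Complete the embedding of $T^\circ$ by Lemma~\ref{lem:extend}(a) in one more trimmed class.

\subsubsection*{Step 8: Hall's condition}
Only plain vertices were placed on segments, so all stems with dead images were embedded before Step~5. Their leaves are matched into $Y\cap\Gamma(Q)\subseteq Z$. Every live vertex has at least $(1-\eps/3)d$ neighbours in $V_0\setminus Z$, and this set is unused. So \eqref{eq:E2} gives (H1).

Let $X$ be a set of at most $b$ unused vertices. The vertices of $X\cap B\cap Y$ are matched to distinct leaves whose stems are adjacent to both $X$ and $B$. By the choice of $B$, the stems of the main forest that are adjacent to $X$ but not to $B$ carry at least $2|X\setminus B|$ leaves. Therefore
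\begin{equation}\label{eq:final}
w(X)\ge|X\cap B\cap Y|+2|X\setminus B|.
\end{equation}
In Case~3b, all unused vertices of $B$ lie in $Y$, and (H2) follows.

In Case~3a, at most $|Q|+n/D^3\le t$ unused vertices of $B$ lie outside $Y$. So \eqref{eq:final} suffices if $|X\setminus B|\ge t$. If $|X|\le t$, the embedding of $T^a$ by Lemma~\ref{lem:absorber} suffices. In the remaining situation, $|X\setminus Y|\le2t$, and $X$ is adjacent to all but at most $t$ stems. At least $s-2t\ge2t$ of the adjacent stems have live images, whereas $Y$ is matched to leaves of stems with dead images. Hence $w(X)\ge|X\cap Y|+2t\ge|X|$.

Thus (H2) holds, and Lemma~\ref{lem:leaves} embeds $T$. This completes the proof of Theorem~\ref{thm:admissible}.\qed

\end{document}
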